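\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}{Condition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\conv}{conv}

\title{A sharp transference theorem for generating sets of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

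\begin{abstract}
We determine the best constant in the transference inequality for generating sets of lattices in arbitrary norms. If every nonzero vector of the dual lattice has dual norm at least $1$, then a lattice of rank $n$ is generated by its vectors of norm at most $(n+1)/2$, and this bound is attained for every $n$. We also show that the interior lattice points of any convex body of lattice width at least $2n+2$ affinely generate the lattice, which is asymptotically optimal. Both results follow from a sharp criterion in terms of volumes of projections, combined with the recently proved symmetric Mahler inequality.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Lambda\subset\RR^n$ be a lattice of rank $n\ge1$ and $K=-K$ a convex body. Write $\Lambda^*$ for the dual lattice and $K^\circ$ for the polar body. The $i$-th successive minimum $\lambda_i(K,\Lambda)$ is the least $r$ such that $rK$ contains $i$ linearly independent vectors of $\Lambda$. We shall be concerned with a larger invariant.

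\begin{definition}
The generating radius $g(K,\Lambda)$ is the least $r$ such that $rK\cap\Lambda$ generates the group $\Lambda$.
\end{definition}

A transference theorem bounds such invariants of $\Lambda$ by those of $\Lambda^*$. The first bound for $\lambda_n(K,\Lambda)\lambda_1(K^\circ,\Lambda^*)$, of factorial size, is due to Mahler \cite{Mah39}. When $K$ is a Euclidean ball, Banaszczyk \cite{Ban93} bounded this product by $n$, and Cai \cite{Cai03} obtained a linear bound with $g$ in place of $\lambda_n$. For general $K$, the best published bound known to us is $O(n\log n)$. It comes from Banaszczyk's estimate \cite{Ban96} for the covering radius $\mu$ and the elementary inequality $g\le2\mu$. Whether the logarithm is needed is a long-standing question, and its precise form for generating sets is the following.

\begin{problem}\label{prob: main}
Determine $\tau_n=\sup g(K,\Lambda)\,\lambda_1(K^\circ,\Lambda^*)$, where the supremum is over all $K$ and $\Lambda$ in dimension $n$.
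\end{problem}

There is a parallel question for bodies without symmetry. The lattice width of a convex body $K\subset\RR^n$ is
\[
w(K)=\min_{u\in\ZZ^n\setminus\{0\}}\ \max_{x,y\in K}\langle u,x-y\rangle .
\]
We say that $K$ has the \emph{spanning property} if the differences of the points of $\Int(K)\cap\ZZ^n$ generate $\ZZ^n$. By the flatness theorem, bodies of large width contain a lattice point, and Reis and Rothvoss \cite{RR23} showed that width $O(n\log^3n)$ is enough. Averkov, Hofscheier and Nill \cite{AHN23} proved that a further factor $O(n)$ forces a unimodular simplex, and deduced that wide lattice polytopes are spanning. In the opposite direction, Mayrhofer, Schade and Weltge \cite{MSW22} found simplices of width $2n-O(\sqrt n)$ without interior lattice points.

We solve Problem \ref{prob: main} in every dimension, and we find the width that forces the spanning property: exactly for symmetric bodies, and asymptotically in general.

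\begin{theorem}\label{thm: transference}
For every $n\ge1$ we have $\tau_n=(n+1)/2$, and the supremum is attained. In particular, $\lambda_n(K,\Lambda)\,\lambda_1(K^\circ,\Lambda^*)\le(n+1)/2$.
\end{theorem}

\begin{theorem}\label{thm: width}
Let $K\subset\RR^n$ be a convex body.
\begin{enumerate}
\item If $K$ is symmetric about some point and $w(K)>n+1$, then $K$ has the spanning property. For every $n$, this fails for some symmetric body of width $n+1$.
\item If $w(K)\ge2n+2$, then $K$ has the spanning property. This fails for some bodies of width $2n-O(\sqrt n)$.
\end{enumerate}
\end{theorem}

For $\ZZ^n$ with the $\ell_1$-norm one has $\mu\cdot\lambda_1(K^\circ,\Lambda^*)=n/2$. Thus even an optimal bound for the covering radius, inserted into $g\le2\mu$, would only give $\tau_n\le n$.

We deduce both theorems from Theorem \ref{thm: volume}, which says that $K$ has the spanning property if its lattice projections have large enough volume. The spanning property means that the monomials with exponents in $\Int(K)$ separate the points of the torus $(\CC^*)^n$. By vanishing, it suffices to find a divisor of small degree that has two given points as log canonical centers. We construct it as a sum of basis divisors of spaces of monomials. These spaces are invariant under translation, which makes all intermediate centers subtori. Moreover, one basis can be adapted to two valuations, so the second point adds nothing to the degree.

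Cutting down log canonical centers by means of volumes is the method of Angehrn--Siu \cite{AS95} and Helmke \cite{Hel97}. Ambro and Ito \cite{AI20} related lattice width to positivity at a general point of a toric variety. Basis divisors come from Fujita--Odaka \cite{FO18} and Blum--Jonsson \cite{BJ20}, their use with two filtrations from Abban--Zhuang \cite{AZ22}, and Lemma \ref{le: sum} is a variant of an argument of Xu--Zhuang \cite{XZ21}. As we recall it, a Brunn--Minkowski estimate for initial exponents also underlies the proof of Fujita's freeness conjecture announced by OpenAI in 2026. Proposition \ref{prop: degree} is an estimate of that kind, and we claim no priority for the idea.

The passage from width to volume uses the symmetric Mahler inequality, proved in the recent preprint \cite{OAI26}. Theorem \ref{thm: volume} does not depend on it. With Kuperberg's published inequality \cite{Kup08} in its place, the upper bounds in Theorems \ref{thm: transference} and \ref{thm: width} hold after multiplication by $4/\pi$.

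\section{The Projection Volume Condition}
This section introduces the hypothesis of Theorem \ref{thm: volume} and compares it with lattice width. We then derive two counting estimates and give the extremal examples.

A convex body is a compact convex set with nonempty interior, and $h_K$ denotes its support function. A \emph{lattice projection} of rank $d$, where $1\le d\le n$, is a surjective homomorphism $\pi:\ZZ^n\to\ZZ^d$, extended linearly to $\RR^n$. We write $e_1,\dots,e_n$ for the standard basis and $\NN=\{0,1,2,\dots\}$.

\subsection{Projection volumes and lattice width}
Put
\[
\sigma(K)=\inf_{d,\pi}\ \bigl(d!\,\vol(\pi K)\bigr)^{1/d},
\]
where $\pi$ runs over the lattice projections of all ranks $d$. This number is unchanged by real translations of $K$.

\begin{condition}[Projection volume condition]
The body $K\subset\RR^n$ satisfies $\sigma(K)>n+1$.
\end{condition}

The following comparison is Makai's argument \cite{Mak78}; see also \cite{ABT16,LX26}.

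\begin{proposition}\label{prop: width and volume}
If $K$ is symmetric about some point, then $\sigma(K)\ge w(K)$. In general, $\sigma(K)>w(K)/2$.
\end{proposition}

\begin{proof}
The Mahler inequality \cite{OAI26} states that $\vol(C)\vol(C^\circ)\ge4^d/d!$ for every convex body $C=-C$ in $\RR^d$.

Let $w=w(K)$, and suppose first that $K=-K$. The body $C=\pi K$ has lattice width at least $w$, so the interior of $(w/2)C^\circ$ contains no nonzero lattice point. Minkowski's theorem gives $\vol(C^\circ)\le(4/w)^d$, and hence $d!\vol(C)\ge w^d$.

For general $K$, the symmetric body $K-K$ has width $2w$. The Rogers--Shephard inequality $\vol(C-C)\le\binom{2d}{d}\vol(C)$ of \cite{RS57} yields
\[
d!\vol(\pi K)\ge(2w)^d\binom{2d}{d}^{-1}\ge2(w/2)^d .
\]
Thus $\sigma(K)\ge2^{1/n}w/2$.
\end{proof}

\subsection{Counting projected lattice points}
From now on, except in the examples and in \S\ref{subsec: proofs}, we assume that $0\in\Int(K)$ and fix an integer $a\ge1$ with
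\[
[-1,1]^n\subseteq aK .
\]
For $l\in\NN$ set $N_l(\pi)=|\pi(lK\cap\ZZ^n)|$. We shall have no control over the projections that arise later, so the next estimates must be uniform in $\pi$.

\begin{lemma}\label{le: count}
\begin{enumerate}
\item If $0<\sigma'<\sigma(K)$, there is an integer $l_0\ge1$ such that $d!\,N_l(\pi)\ge(\sigma'l)^d$ for all $l\ge l_0$, all $d$, and all $\pi$ of rank $d$.
\item For all $\pi$ and all integers $a\le l\le k$,
\[
N_l(\pi)\ge\Bigl(\frac{l-a}{k+a}\Bigr)^nN_k(\pi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix an integer $q\ge\max(1,a\sigma')^n$. Given $\pi$, choose a $d$-element set $J\subseteq\{1,\dots,n\}$ maximizing $|\det(\pi(e_i))_{i\in J}|$. By Cramer's rule, $\pi(e_j)=\sum_{i\in J}c_{ij}\pi(e_i)$ with $|c_{ij}|\le1$. For $j\notin J$, let $q_j$ be the order of $\pi(e_j)$ in $\ZZ^d/\pi(\ZZ^J)$.

Suppose that some $q_j$ exceeds $q$. The points $x+se_j$ with $x\in\ZZ^J$, $0\le x_i\le l/a$ and $s\in\{0,\dots,q-1\}$ have distinct images, and they lie in $lK$ when $l\ge aq$. Hence $N_l(\pi)\ge q(l/a)^d\ge(\sigma'l)^d$.

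Otherwise the real kernel of $\pi$ is spanned by the integer vectors $q_j(e_j-\sum_ic_{ij}e_i)$, which lie in $[-q,q]^n$. Only finitely many kernels arise in this way. For each of them, every lattice point of $(l-nqa)\pi K$ belongs to $\pi(lK\cap\ZZ^n)$. Indeed, take a real preimage $x\in(l-nqa)K$, and move an integral preimage into $x+[-nq,nq]^n$ by adding the above kernel vectors. Therefore $\liminf_l N_l(\pi)/l^d\ge\vol(\pi K)>(\sigma')^d/d!$, and one $l_0$ serves all these kernels.

(2) Let $L=\ker(\pi)\cap\ZZ^n$, and let $m(t)$ be the measure of the image of $tK$ in $\RR^n/L$. The inclusions
\[
(l-a)K\subseteq(lK\cap\ZZ^n)+[0,1)^n\subseteq(l+a)K
\]
give $m(l-a)\le N_l(\pi)\le m(l+a)$. It remains to show that $m(st)\ge s^nm(t)$ for $0<s\le1$.

Let $\|\cdot\|$ be the gauge of $K$. Let $\Omega$ be the set of $x$ such that $\|x\|\le\|x+z\|$ for all $z\in L$, with strict inequality when $z$ is lexicographically positive. This Borel set contains exactly one point of each coset of $L$, and that point has least gauge. Thus $m(t)=\vol(\Omega\cap tK)$. Since
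\[
\|sx+z\|-\|sx\|\ge\|x+z\|-\|x\|,
\]
we have $s\Omega\subseteq\Omega$. Hence $s(\Omega\cap tK)\subseteq\Omega\cap stK$, as required.
\end{proof}

\subsection{Examples}

\begin{proposition}\label{prop: examples}
Let $n\ge1$.
\begin{enumerate}
\item The simplex $K=(n+1)\conv(0,e_1,\dots,e_n)$ has $\sigma(K)=n+1$ and lacks the spanning property.
\item Let $B$ be the unit ball of the $\ell_1$-norm, and let
\[
\Lambda=\ZZ e_1+\dots+\ZZ e_{n-1}+\ZZ\,(\tfrac12,\dots,\tfrac12,1).
\]
Then $\lambda_1(B^\circ,\Lambda^*)=1$, and the vectors of $\Lambda$ of norm less than $(n+1)/2$ lie in a subgroup of index $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A $d$-dimensional lattice polytope has volume at least $1/d!$, so $\sigma(K)\ge n+1$. The identity projection gives equality. The only interior lattice point of $K$ is $(1,\dots,1)$.

(2) A vector $u$ lies in $\Lambda^*$ if and only if $u_1,\dots,u_{n-1}$ and $u_n+\frac12\sum_{i<n}u_i$ are integers. If $u\ne0$, then one of its coordinates is a nonzero integer. As $e_n\in\Lambda^*$, we get $\lambda_1(B^\circ,\Lambda^*)=1$. If the last coordinate of $x\in\Lambda$ is odd, then all other coordinates lie in $\frac12+\ZZ$, so $\|x\|_1\ge1+(n-1)/2$.
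\end{proof}

\section{The Spanning Property}
Our goal here is the following criterion. Its constant is optimal by Proposition \ref{prop: examples}(1).

\begin{theorem}\label{thm: volume}
Every convex body satisfying the projection volume condition has the spanning property.
\end{theorem}

Let $T=(\CC^*)^n$, with identity $\one$ and coordinate ring $R=\CC[t_1^{\pm1},\dots,t_n^{\pm1}]$. For $k\in\NN$, let $R_k$ be the span of the monomials $t^m$ with $m\in kK\cap\ZZ^n$. Then $R_k\subseteq R_{k+1}$ and $R_kR_l\subseteq R_{k+l}$.

By a \emph{valuation} we mean $v=c\ord_E$, where $c\in\QQ_{>0}$ and $E$ is a prime divisor on a smooth variety $Y$ that is proper and birational over $T$. Its \emph{center} is the image of $E$ in $T$, and its log discrepancy is $A(v)=c(1+\ord_EK_{Y/T})$. For an ideal $I\subseteq R$ we put $v(I)=\min_{f\in I}v(f)$, with $v(0)=\infty$. An effective divisor $D$ on $T$ is log canonical if $v(D)\le A(v)$ for all $v$. It is klt at a point if $v(D)<A(v)$ for all $v$ whose center contains that point.

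\subsection{Separating two points}
We begin by reducing the spanning property to the existence of suitable divisors.

\begin{proposition}\label{prop: criterion}
Suppose that for every $\xi\in T\setminus\{\one\}$ there is a log canonical divisor $D=\sum_ic_i\dv(f_i)$, with $c_i>0$ and $0\ne f_i\in R_k$, such that
\begin{enumerate}
\item $k\sum_ic_i<1$, and
\item each of $\one$ and $\xi$ is the center of a valuation $v$ with $v(D)=A(v)$.
\end{enumerate}
Then $K+y$ has the spanning property for every $y\in\RR^n$.
\end{proposition}

\begin{proof}
Let $\mathcal A=\Int(K+y)\cap\ZZ^n$. If $\mathcal A-\mathcal A$ does not generate $\ZZ^n$, there is a point $\xi\ne\one$ at which all $t^m$ with $m\in\mathcal A$ take the same value. We reach a contradiction by finding a linear combination $F$ of these monomials with $F(\one)=1$ and $F(\xi)=0$.

Choose $\eta>0$ with $k\sum c_i+3a\eta<1$. For small $\delta>0$, put
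\[
\varphi=(1-\delta)\sum_ic_i\log|f_i|^2+\eta\log\bigl(|t-\one|^2\,|t-\xi|^2\,(1+|t|^2)\bigr)+\sum_{j=1}^ny_j\log|t_j|^2 .
\]
Since $(1-\delta)D$ is klt, $e^{-\varphi}$ is locally integrable away from $\one$ and $\xi$. Let $v$ be as in (2), and let $\mathfrak m$ be the ideal of its center. For small $\delta$ we have $(1-\delta)v(D)+\eta v(\mathfrak m)>A(v)$, so $e^{-\varphi}$ is integrable near neither point. Writing $x=(\log|t_1|,\dots,\log|t_n|)$, the choice of $\eta$ gives
\begin{equation}\label{eq: growth}
\varphi(t)\le2h_{K+y}(x)+O(1).
\end{equation}

We use the H\"ormander--Demailly theorem \cite[Chapter 5]{Dem12}. On a Stein manifold with a K\"ahler form $\omega$, let $\varphi$ be plurisubharmonic with $i\partial\bar\partial\varphi\ge\eta\omega$. Then every $\bar\partial$-closed $(n,1)$-form that is square integrable against $e^{-\varphi}$ equals $\bar\partial$ of an $(n,0)$-form that is square integrable against $e^{-\varphi}$.

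Take $\omega=i\partial\bar\partial\log(1+|t|^2)$ on $T$, and trivialize the canonical bundle by $\bigwedge_jdt_j/t_j$. Let $\chi$ be smooth and compactly supported, equal to $1$ near $\one$ and to $0$ near $\xi$. We obtain $u$ with $\bar\partial u=\bar\partial\chi$ and $\int_T|u|^2e^{-\varphi}<\infty$, the integral being taken with respect to Haar measure. Near $\one$ and $\xi$ the function $u$ is holomorphic, so it vanishes at both points. Thus $F=\chi-u$ is holomorphic, $F(\one)=1$ and $F(\xi)=0$.

Write $F=\sum_mb_mt^m$. By \eqref{eq: growth} and Parseval's identity,
\[
\sum_m|b_m|^2\int_{\RR^n}e^{2\langle m,x\rangle-2h_{K+y}(x)}\,dx<\infty .
\]
If $m\notin\Int(K+y)$, the integrand is bounded below by a positive constant on a tube around some ray. Hence $b_m=0$ for $m\notin\mathcal A$.
\end{proof}

\subsection{Admissible lists and their cores}
Let $U\subset R$ be a nonzero subspace of finite dimension $N$. A \emph{basis divisor} of $U$ is a divisor $\frac1N\sum_{i=1}^N\dv(f_i)$, where $f_1,\dots,f_N$ is a basis. Let $S(U;v)$ be the largest value of $v$ on such divisors. It is attained by every basis adapted to $v$, that is, by every basis containing a basis of each subspace $\{f\in U:v(f)\ge c\}$. Any two flags in a vector space have a common adapted basis. Hence a single basis of $U$ can be adapted to any two given valuations.

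\begin{definition}
Consider a list of pairs $(U_1,\rho_1),\dots,(U_r,\rho_r)$, where each $U_j\ne0$ is spanned by finitely many monomials and $\rho_j\in\QQ_{>0}$. The list is admissible if
\[
\Phi(v):=A(v)-\sum_{j=1}^r\rho_jS(U_j;v)\ge0
\]
for all valuations $v$. A valuation is tight if $\Phi(v)=0$.
\end{definition}

Equivalently, the list is admissible if $\sum\rho_jD_j$ is log canonical whenever each $D_j$ is a basis divisor of $U_j$. Translations of $T$ preserve every $U_j$, and therefore preserve $\Phi$.

\begin{proposition}\label{prop: core}
Fix an admissible list.
\begin{enumerate}
\item Let $u,v$ be tight valuations whose centers contain $\one$, and let $I_1,\dots,I_s$ be ideals. There is a tight valuation $v'$ whose center contains $\one$, with
\[
S(U_j;v')=S(U_j;u)+S(U_j;v),\qquad v'(I_i)\ge u(I_i)+v(I_i)
\]
for all $i,j$.
\item If there are tight valuations, then among their centers containing $\one$ there is one that lies in all the others. It is a subtorus.
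\end{enumerate}
\end{proposition}

We call this subtorus the \emph{core} of the list. If no valuation is tight, the core is defined to be $T$. The proposition rests on the following lemma.

\begin{lemma}\label{le: sum}
Let $u,v$ be valuations whose centers contain $\one$, and let $\mathcal F\subset R\setminus\{0\}$ be finite. There is a valuation $v'$ whose center contains $\one$, such that $A(v')\le A(u)+A(v)$ and $v'(f)\ge u(f)+v(f)$ for all $f\in\mathcal F$.
\end{lemma}

\begin{proof}
Put $b_f=u(f)+v(f)$. After discarding the $f$ with $b_f=0$, and adding an element if necessary, we may assume that $\mathcal F\ne\emptyset$ and all $b_f>0$. Choose $q>0$ such that all $q/b_f$ are integers, and set
\[
\mathfrak a=(f^{q/b_f}:f\in\mathcal F),\qquad c=\frac{A(u)+A(v)}q .
\]
The summation formula for multiplier ideals \cite{Tak06,JM08} states that
\[
\mathcal J\bigl((\mathfrak a_1+\dots+\mathfrak a_s)^c\bigr)=\sum_{c_1+\dots+c_s=c,\ c_i\ge0}\mathcal J(\mathfrak a_1^{c_1}\cdots\mathfrak a_s^{c_s}).
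\]
If $\mathcal J(\mathfrak a^c)$ were trivial at $\one$, then some divisor $D=\sum_fc_f(q/b_f)\dv(f)$ with $\sum c_f=c$ would be klt at $\one$. This is impossible, because $u(D)+v(D)=cq=A(u)+A(v)$. Hence there is a divisor $E$ whose center contains $\one$ and for which $A(\ord_E)\le c\ord_E(\mathfrak a)$. Take $v'=(q/\ord_E(\mathfrak a))\ord_E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: core}]
(1) Apply Lemma \ref{le: sum} to a set $\mathcal F$ containing generators of each $I_i$ and, for each $j$, a basis of $U_j$ adapted to both $u$ and $v$. This gives the inequalities for the ideals, and also $S(U_j;v')\ge S(U_j;u)+S(U_j;v)$. Thus
\[
0\le\Phi(v')\le\Phi(u)+\Phi(v)=0 .
\]
Since all $\rho_j$ are positive, equality holds for every $j$.

(2) By translation, some tight valuation has a center containing $\one$. Let $Z$ be such a center of least dimension, and let $Z'$ be any other. Part (1), applied to the ideals of $Z$ and $Z'$, produces such a center inside $Z\cap Z'$. Hence $Z\subseteq Z'$. For $z\in Z$ we may take $Z'=z^{-1}Z$, which gives $Z=z^{-1}Z$. So $Z$ is an irreducible closed subgroup of $T$.
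\end{proof}

\begin{lemma}\label{le: step}
Let $Z$ be the core of an admissible list. Let $U$ be spanned by finitely many monomials, with $\dim U\ge2$, and suppose that restriction to $Z$ is injective on $U$. Then for some $\rho\in\QQ_{>0}$ the list extended by $(U,\rho)$ is admissible, and its core is properly contained in $Z$.
\end{lemma}

\begin{proof}
Let $D=\sum\rho_jD_j$ with $D_j$ a basis divisor of $U_j$, and let $B$ be a basis divisor of $U$. The supremum of the $c$ for which $D+cB$ is log canonical equals
\[
c(D,B)=\min_E\frac{A(\ord_E)-\ord_E(D)}{\ord_E(B)}\in\QQ_{\ge0}\cup\{\infty\},
\]
where $E$ runs over the divisors with $\ord_E(B)>0$ on a log resolution. The choices of bases form an algebraic variety. By resolution of singularities, generic smoothness and Noetherian induction, this variety has a finite stratification with a simultaneous log resolution over each stratum. So $c(D,B)$ takes finitely many values. Let $\rho$ be the least one. It is finite because some nonzero element of $U$ vanishes at $\one$.

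We now have $\Phi(v)\ge\rho S(U;v)$ for all $v$, with equality for some $u$ satisfying $S(U;u)>0$. After a translation, the center of $u$ contains $\one$. A nonzero element of $U$ vanishes on this center, so the center does not contain $Z$. Consequently $u$ is not tight for the original list, and $\rho>0$.

The extended list is admissible, and $u$ is tight for it. If $Z\ne T$, a tight valuation $v$ with center $Z$ has $S(U;v)=0$ and remains tight. In either case the new core lies both in $Z$ and in the center of $u$.
\end{proof}

\subsection{The degree estimate}\label{subsec: degree}
Fix $0<\sigma'<\sigma(K)$, let $l_0$ be as in Lemma \ref{le: count}, and take an integer $k>2a+l_0$. We construct an admissible list, starting from the empty list and its core $Z_1=T$.

Suppose that the first $j-1$ pairs have been chosen and that their core $Z_j$ has positive dimension. Let $I_j\subset R$ be the ideal of $Z_j$. Restriction of characters to $Z_j$ is a lattice projection $\pi_j$. Choose one point of $kK\cap\ZZ^n$ above each point of $\pi_j(kK\cap\ZZ^n)$, and let $U_j$ be spanned by the corresponding monomials. Then $\dim U_j\ge2$ and
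\begin{equation}\label{eq: splitting}
R_k=U_j\oplus(R_k\cap I_j).
\end{equation}
Lemma \ref{le: step} supplies $\rho_j$. After $r\le n$ steps we have a chain of cores
\[
T=Z_1\supsetneq Z_2\supsetneq\dots\supsetneq Z_r\supsetneq Z_{r+1}=\{\one\}.
\]

\begin{proposition}\label{prop: degree}
We have $\kappa\sum_{j=1}^r\rho_j\le1$, where
\[
\kappa=\frac{\sigma'\,(k-2a-l_0)^{n+1}}{(n+1)(k+a)^n}-1 .
\]
\end{proposition}

\begin{proof}
Write $Z=Z_r$ and $d=\dim Z\ge1$. We assume $r\ge2$ and treat $r=1$ at the end.

\smallskip
\textbf{Step 1: A tight valuation with center $Z$.}
We claim that there is a tight valuation $v$ with center $Z$ such that
\begin{equation}\label{eq: separation}
v(I_i)>\dim(U_i)\,S(U_i;v)\qquad(1\le i\le r).
\end{equation}
For $2\le j\le r$, let $v_j$ be a valuation with center $Z_j$ that is tight for the first $j-1$ pairs. We have $S(U_i;v_j)=0$ for $i\ge j$, so $v_j$ is tight for the longer lists as well.

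We work with the list of the first $r-1$ pairs, whose core is $Z$. Start with $v=v_r$, which satisfies \eqref{eq: separation} for $i=r$. Suppose that $2\le j<r$ and that $v$ satisfies \eqref{eq: separation} for all $i>j$. Apply Proposition \ref{prop: core}(1) to $v$, a large multiple of $v_j$, and the ideals $I_1,\dots,I_r$. The resulting tight valuation is positive on $I_r$, so its center is again $Z$. The numbers $S(U_i;v)$ with $i\ge j$ are unchanged, no $v(I_i)$ decreases, and $v(I_j)$ becomes as large as we wish. So \eqref{eq: separation} now holds for all $i\ge j$.

This proves \eqref{eq: separation} by descending induction, the case $i=1$ being automatic because $I_1=0$. Since $S(U_r;v)=0$, the valuation $v$ is tight for the whole list. After scaling, $v=\ord_E$ for a prime divisor $E$ on a smooth model $Y$.

\smallskip
\textbf{Step 2: Initial exponents.}
Let $p\in E$ be a general point and $z\in Z$ its image. The map $E\to Z$ is smooth at $p$, and near $p$ the divisor $K_{Y/T}$ is supported on $E$. Among the functions $t_i-t_i(z)$, choose local coordinates $y_1,\dots,y_d$ on $Z$ at $z$. Complete them to local coordinates $(x,y,x')$ on $Y$ at $p$, where $x$ is an equation of $E$ and $x'$ has $n-d-1$ components.

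Order the monomials $x^\alpha y^\beta x'^\gamma$ first by $\alpha$, then by $|\beta|=\sum\beta_i$, and then lexicographically. For $0\ne f\in R$, let $\nu(f)=(\alpha,\beta,\gamma)$ be the least exponent in its expansion at $p$. The map $\nu$ is additive on products, and it takes exactly $N$ values on the nonzero elements of any $N$-dimensional subspace.

Fix $j$, and put $\Gamma_l=\nu(R_l\setminus I_j)$ for $0\le l\le k$. Decompose $f\in R_l\setminus I_j$ as $f'+f''$ according to \eqref{eq: splitting}. By \eqref{eq: separation},
\[
v(f')\le\dim(U_j)S(U_j;v)<v(f''),
\]
so $\nu(f)=\nu(f')$. It follows that
\[
|\Gamma_l|=N_l(\pi_j),\qquad\Gamma_k=\nu(U_j\setminus\{0\}).
\]
If $f\in R_l\setminus I_r$, then $f|_E$ is pulled back from $Z$, so $\nu(f)=(0,\beta,0)$. These $\beta$ form a set $B_l\subset\NN^d$ with $N_l(\pi_r)$ elements. The squarefree products of the $y_i$ lie in $R_a$, so $\{0,1\}^d\subseteq B_a$. Since $I_j$ is prime and contained in $I_r$, multiplication gives
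\begin{equation}\label{eq: sumset}
\Gamma_{k-l-a}+\bigl(0,\,B_l+\{0,1\}^d,\,0\bigr)\subseteq\Gamma_k\qquad(0\le l\le k-a).
\end{equation}

\smallskip
\textbf{Step 3: The mean of $|\beta|$ on $\Gamma_k$ is at least $d\kappa$.}
For $\tau=(\alpha,\gamma)$, set
\[
G_\tau(l)=\{\beta:(\alpha,\beta,\gamma)\in\Gamma_l\},\qquad s_\tau=\bigl(d!\,|G_\tau(k)|\bigr)^{1/d}.
\]
For nonempty finite sets $G,B\subset\ZZ^d$, the Brunn--Minkowski inequality for $G+[0,1]^d$ and $B+[0,1]^d$ reads
\[
|G+B+\{0,1\}^d|^{1/d}\ge|G|^{1/d}+|B|^{1/d};
\]
compare \cite{GT06}. Let $l_0\le l\le k-2a$. Together with \eqref{eq: sumset} and Lemma \ref{le: count}(1), this gives
\[
(s_\tau-\sigma'l)_+^d\ge d!\,|G_\tau(k-l-a)|,
\]
which also holds when the right side is zero. Summing over $\tau$ and using Lemma \ref{le: count}(2), we find
\[
\sum_\tau(s_\tau-\sigma'l)_+^d\ge d!\,|\Gamma_k|\Bigl(\frac{k-l-2a}{k+a}\Bigr)^n .
\]
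Now sum over $l$ and compare both sides with integrals. The result is
\begin{equation}\label{eq: moment}
\sum_\tau\frac{s_\tau^{d+1}}{(d+1)!}\ge(\kappa+1)\,|\Gamma_k| .
\end{equation}

Among the subsets of $\RR_{\ge0}^d$ of volume $s^d/d!$, the integral of the coordinate sum is least on the simplex where that sum is at most $s$. There it equals $d\,s^{d+1}/(d+1)!$. Applying this to $G_\tau(k)+[0,1]^d$, we obtain
\[
\sum_{\beta\in G_\tau(k)}(|\beta|+d)\ge\frac{d\,s_\tau^{d+1}}{(d+1)!}.
\]
By \eqref{eq: moment}, the mean of $|\beta|$ on $\Gamma_k$ is at least $d\kappa$.

\smallskip
\textbf{Step 4: Perturbing $v$.}
Let $N$ be an integer larger than every $|\beta|$ occurring in the sets $\nu(U_j\setminus\{0\})$. Let $u$ be the monomial valuation along $\{x=y_1=\dots=y_d=0\}$ with $u(x)=N$ and $u(y_i)=1$. It is divisorial, and $A(u)=NA(v)+d$.

If $f\in U_j$ and $\nu(f)=(\alpha,\beta,\gamma)$, then $u(f)\ge N\alpha+|\beta|$. A basis of $U_j$ with distinct values of $\nu$ is adapted to $v$. Evaluating $u$ on such a basis and using Step 3, we get
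\[
S(U_j;u)\ge N\,S(U_j;v)+d\kappa\qquad(1\le j\le r).
\]
Therefore
\[
0\le\Phi(u)\le N\Phi(v)+d-d\kappa\sum_j\rho_j=d\Bigl(1-\kappa\sum_j\rho_j\Bigr).
\]

If $r=1$, then $Z=T$ and Step 1 is not needed. Steps 2 and 3 apply with $Y=T$, $p=\one$ and the coordinates $y_i=t_i-1$ alone. For $u=\ord_{\one}$ they give $S(U_1;u)\ge n\kappa$, and $A(u)=n$ yields $\kappa\rho_1\le1$.
\end{proof}

\subsection{Proofs of the theorems}\label{subsec: proofs}

\begin{proof}[Proof of Theorem \ref{thm: volume}]
Write the given body as $K+y$ with $0\in\Int(K)$. Choose $\sigma'$ with $n+1<\sigma'<\sigma(K)$. As $k\to\infty$ we have $\kappa/k\to\sigma'/(n+1)>1$, so we may fix $k$ with $\kappa>k$. The list constructed in \S\ref{subsec: degree} then satisfies $k\sum\rho_j<1$, by Proposition \ref{prop: degree}.

Its core is $\{\one\}$, so some tight valuation $v$ has center $\one$. Given $\xi\ne\one$, the translate $v_\xi$ with center $\xi$ is also tight. For each $j$ choose a basis of $U_j$ adapted to both $v$ and $v_\xi$, and let $D_j$ be its basis divisor. Then $D=\sum\rho_jD_j$ is log canonical, $v(D)=A(v)$ and $v_\xi(D)=A(v_\xi)$. Proposition \ref{prop: criterion} now applies.
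\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: width}]
The two sufficient conditions follow from Theorem \ref{thm: volume} and Proposition \ref{prop: width and volume}. For sharpness in (1), identify the lattice of Proposition \ref{prop: examples}(2) with $\ZZ^n$. The body $\frac{n+1}2B$ has width $n+1$, and its interior lattice points lie in a subgroup of index $2$. For (2), take the simplices of \cite{MSW22}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: transference}]
We may assume that $\Lambda=\ZZ^n$ and $\lambda_1(K^\circ,\Lambda^*)=1$. Then $w(rK)=2r$. By Theorem \ref{thm: width}(1), the set $rK\cap\Lambda$ generates $\Lambda$ for every $r>(n+1)/2$. Hence $\lambda_n(K,\Lambda)\le g(K,\Lambda)\le(n+1)/2$. Proposition \ref{prop: examples}(2) shows that the bound for $g$ is attained.
\end{proof}

A lattice polytope is called spanning if its lattice points affinely generate the ambient lattice. We record the consequence for the setting of \cite{AHN23}.

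\begin{corollary}
An $n$-dimensional lattice polytope that is not spanning has lattice width at most $2n+1$. If it is centrally symmetric, its lattice width is at most $n+1$.
\end{corollary}

\section{Open Questions}
Theorem \ref{thm: transference} leaves open the best constants for two neighboring invariants.

For successive minima, the example of Proposition \ref{prop: examples}(2) contains $2e_n$ and has $\lambda_n=\min(2,(n+1)/2)$. Thus our bound for $\lambda_n(K,\Lambda)\lambda_1(K^\circ,\Lambda^*)$ is attained when $n\le3$. Its linear order is optimal, by the Conway--Thompson self-dual lattices \cite[Chapter II, \S9]{MH73}. We do not claim that the constant is optimal for $n\ge4$, and our argument does not reach the intermediate minima.

\begin{problem}
Is $\lambda_i(K,\Lambda)\,\lambda_{n+1-i}(K^\circ,\Lambda^*)\le(n+1)/2$ for all $i$? What is the best constant for $i=n$?
\end{problem}

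A generating set need not contain a basis, and separation of points on the torus does not detect the difference. A basis at the same threshold would require another idea.

\begin{problem}
If $\lambda_1(K^\circ,\Lambda^*)=1$, does $\frac{n+1}2K$ contain a basis of $\Lambda$?
\end{problem}

\end{document}
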